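# The ground-state energy of mean-field quantum spin glasses with non-commuting interactions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the ground-state energy per qubit of the quantum $p$-spin model, optimized over all states, converges for every $p\ge2$. This proves a conjecture of Anschuetz, Gamarnik and Kiani. The same result holds for the quantum Heisenberg spin glass. The limit is given by a variational formula: a classical Parisi term on the Bloch ball, plus a correction computed from one qubit coupled to a bosonic bath.

## 1. Introduction

Fix $p\ge2$. Let $g=(g_a)_{a\in\{1,2,3\}^p}$ be a centered real Gaussian tensor whose law is invariant under permutations of its $p$ slots. Take an independent copy $g_I$ for each $I=\{i_1<\dots<i_p\}\subset[N]$, and define on $N$ qubits
$$H=c_N\sum_{I,a}g_{I,a}\sigma_I^a,\qquad \sigma_I^a=\sigma_{i_1}^{a_1}\cdots\sigma_{i_p}^{a_p},\qquad c_N^2=N\Big/\binom Np ,$$
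where $\sigma^1,\sigma^2,\sigma^3$ are the Pauli matrices. For a $3\times3$ matrix $A$, put
$$\xi(A)=\sum_{a,b}\mathbb E[g_ag_b]\prod_{k=1}^pA_{a_kb_k}.$$
Write $\xi'$ for its gradient and $A:A'=\sum A_{ab}A'_{ab}$. We assume that $\xi$ is convex on real positive semidefinite matrices. The two main examples are:

* the **quantum $p$-spin model**, with i.i.d. standard $g_a$ and $\xi(A)=(\operatorname{tr}A)^p$;
* the **Heisenberg spin glass** of Bray and Moore [BM], with $p=2$, $g_{ab}=g_0\delta_{ab}$ for a standard Gaussian $g_0$, and $\xi(A)=A:A$.

Since $H$ and $-H$ have the same law, we study $\lambda_{\max}(H)$.

**Previous results.** Anschuetz, Gamarnik and Kiani [AGK] conjectured that $\lambda_{\max}(H)/N$ converges in the quantum $p$-spin model. They proved convergence of the maximum over *product* states for even $p$. Bhattacharya [Bh] identified that product-state limit for all $p$. For $\lambda_{\max}$ itself, only bounds were known [AGK, ACKK]. They show that product states are far from optimal for large $p$; see [AlGK] for much stronger obstructions.

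The limit is known for commuting interactions in a transverse field [Cr, AB, MW], where the path integral is positive. Manai and Warzel [MW] describe the non-commuting case as "wide open". He [He] determined the spectral edge of the fermionic SYK model. There the quenched and annealed free energies agree, so no glassy order has to be handled.

**What is new.** Theorem 1 proves that $\lambda_{\max}(H)/N$ converges, and identifies the limit, for all the models above. We do not treat the free energy at positive temperature.

**Method.** We start from the idea of [Bh]: Bloch vectors turn the problem into a classical vector spin glass, which the self-overlap-corrected Parisi formula solves. We apply this to the one-qubit marginals of an *entangled* state. These lie inside the Bloch ball, and we constrain their empirical law. The remaining energy is a quantum TAP correction, in the spirit of [BC]. We bound it from above by an equilibrium cavity argument, and attain it by a real-time evolution.

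## 2. The formula

### The classical term

Let $\mathbb B$ be the closed unit ball of $\mathbb R^3$, with normalized Lebesgue measure $dx$. For $x\in\mathbb B^N$, let $H(x)=c_N\sum g_{I,a}x_I^a$ be the energy of the product state with Bloch vectors $x_j$. Let $\nu_x$ be their empirical law.

Let $\mathfrak R$ be the Ruelle cascade whose overlap $\alpha\wedge\alpha'$ is uniform on $[0,1]$. For $\gamma>1$ and $V\in C(\mathbb B)$, the Parisi value is
$$\mathcal P_\gamma(V)=\inf_\pi\Big\{\mathbb E\log\iint e^{\gamma z(\alpha)\cdot x-\frac{\gamma^2}2x\cdot\xi'(\pi(1))x+V(x)}dx\,\mathfrak R(d\alpha)+\frac{\gamma^2}2\int_0^1\big(\pi:\xi'(\pi)-\xi(\pi)\big)\Big\}.$$
Here $\pi$ ranges over left-continuous increasing paths of real positive semidefinite matrices, and $z$ is centered Gaussian with covariance $\xi'(\pi(\alpha\wedge\alpha'))$.

For a law $\nu$ on $\mathbb B$, let $\nu^\delta$ be the law of $(1-\delta)x+\delta x'$, where $x\sim\nu$ and $x'$ is independent and uniform on $\mathbb B$. Set
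$$A_\gamma(\nu)=\frac{\gamma^2}2\xi\Big(\int xx^Td\nu\Big)+\inf_V\Big\{\mathcal P_\gamma(V)-\int V\,d\nu\Big\},\qquad \mathcal G(\nu)=\lim_{\gamma\to\infty}\frac{A_\gamma(\nu^{1/\gamma})}\gamma .$$
Proposition 3 shows that this limit exists.

### The one-qubit problem

Fix $\beta>0$. For Hermitian $A$ and $\beta\ge\tau_1\ge\dots\ge\tau_n\ge0$, write
$$\langle Y_1(\tau_1)\cdots Y_n(\tau_n)\rangle=\operatorname{Tr}\big(e^{(\beta-\tau_1)A}Y_1e^{(\tau_1-\tau_2)A}\cdots Y_ne^{\tau_nA}\big)\big/\operatorname{Tr}e^{\beta A}.$$
Factors inside a bracket are always put in this time order. Hölder's inequality gives
$$|\langle Y_1(\tau_1)\cdots Y_n(\tau_n)\rangle|\le\textstyle\prod_k\|Y_k\|.\tag{1}$$
By Duhamel's expansion, the bracket for $A+V$ is $\langle Ye^{\int_0^\beta V(\tau)d\tau}\rangle/\langle e^{\int_0^\beta V(\tau)d\tau}\rangle$. The denominator is at least $e^{\beta\langle V\rangle}$ by the Peierls–Bogoliubov inequality.

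Let $\mathcal X$ be the real Banach space of continuous Hermitian $3\times3$ matrix functions on $[0,\beta]$ with $K(\beta-\tau)=K(\tau)^T$, under the uniform norm. Let $\mathcal K\subset\mathcal X$ be the cone of *thermal kernels*
$$K(\tau)=\int_{\mathbb R}e^{-\tau\omega}\mu_K(d\omega),\qquad \mu_K(-d\omega)=e^{-\beta\omega}\mu_K(d\omega)^T,$$
where $\mu_K$ is a finite measure with positive semidefinite values. The cone is closed, by the continuity theorem for Laplace transforms. Each kernel extends boundedly to $0\le\operatorname{Re}\tau\le\beta$. For $0<\tau\le\beta$, put $K(-\tau)=K(\tau)^T$. One such kernel is
$$B(\tau)=\int_1^2\frac{e^{-\tau\omega}+e^{-(\beta-\tau)\omega}}{1+e^{-\beta\omega}}\,d\omega\;I_3 .$$

For $h\in\mathbb R^3$, let $\langle\cdot\rangle_h$ be the one-qubit bracket for $A=h\cdot\sigma$. For $K\in\mathcal K$, define
$$Z[Y]=\Big\langle Y\exp\Big(\frac12\int_0^\beta\!\!\int_0^\beta\sigma(\tau)\cdot K(\tau-\tau')\sigma(\tau')\,d\tau\,d\tau'\Big)\Big\rangle_h$$
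by its power series, which converges by (1). Put
$$m_{h,K}=\frac{Z[\sigma(0)]}{Z[1]},\qquad D_{h,K}(\tau)=\frac{Z[\sigma(\tau)\sigma(0)^T]}{Z[1]}-m_{h,K}m_{h,K}^T .$$
If $h$ has law $\zeta$, let $\nu_{\zeta,K}$ be the law of $m_{h,K}$. Let $q=q_{\zeta,K}$ and $D=D_{\zeta,K}$ be the $\zeta$-averages of $m_{h,K}m_{h,K}^T$ and $D_{h,K}$. Finally, set
$$\Gamma=\xi'(q+D)-\xi'(q),\qquad f=\xi(q+D)-\xi(q)-\xi'(q):D.\tag{2}$$
Call $(\beta,\zeta,K)$ **admissible** if $K\in\mathcal K$ and $K-\Gamma_{\zeta,K}-\eta B\in\mathcal K$ for some $\eta>0$.

**Theorem 1.** *Almost surely and in $L^1$,*
$$\lim_{N\to\infty}\frac{\lambda_{\max}(H)}N=E^*:=\sup_{(\beta,\zeta,K)\text{ admissible}}\Big\{\mathcal G(\nu_{\zeta,K})+\int_0^\beta\big[f_{\zeta,K}(\tau)-f_{\zeta,K}(\beta/2)\big]d\tau\Big\}.$$

The function $\lambda_{\max}(H)$ is $C\sqrt N$-Lipschitz in the underlying standard Gaussians. By Gaussian concentration, it suffices to prove that its expectation, divided by $N$, tends to $E^*$.

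## 3. Preliminaries

Write the sum of the terms of $H$ containing site $j$ as $\sigma_j\cdot\varphi_j$. Put
$$L_N=N^{-1}\Big(\|H\|+\sum_a\Big\|\sum_j(\varphi_j^a)^2\Big\|\Big).$$

**Lemma 2.** *We have $\mathbb P(L_N>C+t)\le Ce^{-cNt}$. Also $|H(x)-H(x')|\le\sqrt{NL_N}\,|x-x'|$ on $\mathbb B^N$.*

*Proof.* Wick's formula gives $\mathbb E\operatorname{Tr}e^{\pm H}\le2^Ne^{CN}$.

Split $\varphi_j^a=\sum_{r\le p}\varphi_{j,r}^a$ according to the position $r$ of $j$ in $I$. For fixed $r$ these matrices are independent over $j$, and Wick's formula gives $\|\mathbb Ee^{c(\varphi_{j,r}^a)^2}\|\le2$ for small $c$. Iterating the Golden–Thompson inequality gives $\mathbb E\operatorname{Tr}e^{c\sum_j(\varphi_{j,r}^a)^2}\le4^N$. Markov's inequality now proves the tail bound.

Finally, $\partial H/\partial x_j^a$ is the expectation of $\varphi_j^a$ in the product state, so $|\nabla H|^2\le NL_N$. ∎

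Let $G_N(m)$ be the maximum of $H(m')/N$ over all rearrangements $m'$ of $m\in\mathbb B^N$.

**Proposition 3.** *The limit $\mathcal G$ exists and is Lipschitz for the Wasserstein distance $W_2$. Moreover, $\sup_m|G_N(m)-\mathcal G(\nu_m)|\to0$ almost surely and in $L^1$.*

*Proof.* We use the Parisi formula of [CM, Corollary 8.3], as restated in [Ch, §1.1]. For a centered Gaussian process $H$ with covariance $N\xi(N^{-1}\sum x_jx_j'^T)$, with $\xi$ convex on positive semidefinite matrices, it says
$$\frac1N\mathbb E\log\int_{\mathbb B^N}\exp\Big(\gamma H(x)-\frac{\gamma^2N}2\xi\Big(\frac1N\sum x_jx_j^T\Big)+\sum V(x_j)\Big)dx\to\mathcal P_\gamma(V).$$
Our covariance differs from this by $O(1)$, so Gaussian interpolation gives the same limit. By concentration and separability, the convergence holds without the expectation, almost surely for all $\gamma,V$ at once. Work on this event, and assume also that $L_N$ is eventually bounded by a constant.

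The functional $\mathcal P_\gamma$ is convex. Along any line it is an infimum of functions with uniformly bounded second derivatives, so it is Gateaux differentiable (as in [Ch]). The abstract Gärtner–Ellis theorem [DZ, Corollary 4.6.14] states that a finite, Gateaux differentiable limiting log-Laplace transform, with exponential tightness, gives a large deviation principle whose rate is its Legendre transform. Apply it to $\nu_x$ and restore the $\xi$ term, which is continuous in $\nu_x$. For
$$F_N(\nu,\epsilon)=\frac1N\log\int_{W_2(\nu_x,\nu)<\epsilon}e^{\gamma H(x)}dx,$$
we find that both $\liminf_NF_N$ and $\limsup_NF_N$ tend to $A_\gamma(\nu)$ as $\epsilon\downarrow0$.

Let $\nu_m\to\nu$ and $\delta=1/\gamma$. Then
$$(1-\delta)^pG_N(m)-3\delta\log\gamma-o(1)\le\delta F_N(\nu^\delta,\epsilon)\le G_N(m)+C(\delta+\epsilon)+o(1).$$
The upper bound is Lemma 2. For the lower bound we use multilinearity, as in [Bh]. Arrange $m$ optimally and take $x_j=(1-\delta)m_j+\delta x_j'$, with independent uniform $x_j'$. This law has density at most $\delta^{-3N}$ and mean energy $(1-\delta)^pH(m)$, and $\nu_x\to\nu^\delta$ in probability. Apply Jensen's inequality to it, conditioned on $W_2(\nu_x,\nu^\delta)<\epsilon$.

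Thus every limit point of $G_N(m)$ is within $C(1+\log\gamma)/\gamma$ of $A_\gamma(\nu^{1/\gamma})/\gamma$. So both quantities converge, to the same limit. Lemma 2 and compactness give the remaining claims. ∎

The next lemma identifies the one-qubit problem with a spin–boson model. Suppose $\omega$ is a self-adjoint operator on a Hilbert space $\mathfrak h$, and $v_1,v_2,v_3\in\mathfrak h$ satisfy $(v_a,e^{-\mathrm it\omega}v_b)=K_{ab}(\mathrm it)$. On the bosonic Fock space $\mathcal F(\mathfrak h)$, let $\hat\omega$ be the second quantization of $\omega$. Let $\Phi^a(t)$ be the sum of the creation and annihilation operators of $e^{\mathrm it\omega}v_a$.

**Lemma 4.** *For $K\in\mathcal K$ we have $Z[1]\ge1$, $m_{h,K}\in\mathbb B$ and $D_{h,K}\in\mathcal K$. There is a unit vector $\Omega\in\mathbb C^2\otimes\mathbb C^2\otimes\mathcal F(\mathfrak h)$ with the following property, for every $T$. Start at time $-T$ from $e^{-\mathrm iT\hat\omega}\Omega$, and evolve under the Hamiltonian $-(h+\Phi(t))\cdot\sigma$, with $\sigma$ acting on the first factor. Then the Heisenberg spins have mean $m_{h,K}$, and their covariance at times $t,s$ is $D_{h,K}(\mathrm i(t-s))$.*

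*Proof.* Conjugation by $e^{-\mathrm iT\hat\omega}$ shifts time, so take $T=0$. Identify $\mathbb C^2\otimes\mathbb C^2$ with the $2\times2$ matrices. Let $\Omega_0\propto e^{\beta h\cdot\sigma/2}\otimes\mathrm{vac}$ be a unit vector, $L=\hat\omega-[h\cdot\sigma,\,\cdot\,]$ and $V=\sigma\cdot\Phi(0)$. Put
$$\Omega=Z[1]^{-1/2}\sum_n\int_{s_k\ge0,\ \sum s_k\le\beta/2}e^{-s_1L}V\cdots e^{-s_nL}V\,\Omega_0\,ds.$$
Only the vectors $e^{-\tau\omega}v_a\in\mathfrak h$ with $0\le\tau\le\beta/2$ occur. By Wick's formula and (1), the $n$th integral has norm at most $C^n/\sqrt{n!}$. The real-time Dyson series converges in the same way. Hence every quantity in the lemma is given by absolutely convergent Wick series in the values of $K$ on the strip.

Suppose $\mu_K$ is finitely supported and has no atom at $0$. Then $\Phi$ is the field of finitely many thermal oscillators, and $\Omega$ is the standard vector of the coupled Gibbs state (see [DJP]). By Duhamel's expansion, $m_{h,K}$ and $D_{h,K}$ are the magnetization and correlation function of that state, so all the claims hold.

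Any $K\in\mathcal K$ is a bounded, locally uniform limit on the strip of such kernels. The series pass to the limit, and the spectral measures of $D_{h,K}$ converge weakly. ∎

By the Schur product theorem, if $q$ is real positive semidefinite and $D\in\mathcal K$, then (2) defines $\Gamma\in\mathcal K$ and a scalar thermal kernel $f$. Scalar thermal kernels, such as $f$ and $\operatorname{tr}D$, are nonnegative and minimal at $\beta/2$.

**Lemma 5.** *Let $K,K'$ range over a bounded subset of $\mathcal K$.*

1. *$m_{h,K}$ and $D_{h,K}\in\mathcal X$ are uniformly Lipschitz in $h$, and in $K$ for the $L^1$ norm.*
2. *$D_{\zeta,K}$ and $(D_{\zeta,K}-D_{\zeta,K'})/\|K-K'\|$ are bounded, with modulus of continuity $s\mapsto C\int\min\{1,(1+|h|)s\}\,d\zeta$. The same holds for $\Gamma$.*

*Proof.* Estimate the series termwise, using (1) and $Z[1]\ge1$. For the second part, moving $\sigma(\tau)$ by $s$ changes an integrand by at most $2|h|s$, unless an integration variable is crossed. In the $n$th term this happens on a fraction $O(ns)$ of the domain. ∎

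In particular, for fixed $\beta$ the functional in Theorem 1 is bounded and continuous in $(\zeta,K)$.

## 4. The lower bound

Fix an admissible $(\beta,\zeta_*,K_*)$. We attach a bath to each qubit and then let the interaction replace part of that bath. This is arranged so that each qubit sees the same total noise at all times.

### 4.1. Making room in the bath

Let $\varpi$ be the triangular probability density on $[-\delta,\delta]$. Its Fourier transform is
$$w(t)=\Big(\frac{\sin(\delta t/2)}{\delta t/2}\Big)^2\in L^1(\mathbb R).$$

**Lemma 6.** *There are $\delta>0$ arbitrarily small and $(\zeta,K)$ arbitrarily close to $(\zeta_*,K_*)$, with $\zeta$ finitely supported and $K\in\mathcal K$, such that $\mu_K\ge\varpi*\mu_\Gamma$ for $\Gamma=\Gamma_{\zeta,K}$.*

*Proof.* The scalar thermal kernel $k_\delta(\tau)=\int e^{-\tau\omega}e^{\beta(\omega+\delta)/2}\varpi(\omega)d\omega$ tends to $1$ uniformly as $\delta\to0$, and its measure dominates $\varpi$. So it suffices to arrange $K-k_\delta\Gamma_{\zeta,K}\in\mathcal K$.

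Write $\Gamma_*=\Gamma_{\zeta_*,K_*}$. For $r\le1$ and $K\in\mathcal K_r:=\{K\in\mathcal K:\|K-K_*\|\le r\}$, put $F_K=(\Gamma_{\zeta_*,K}-\Gamma_*)/r$. By Lemma 5, all $F_K$ lie in a compact set independent of $r$.

The functions
$$\int_1^2\big[e^{-\tau\omega}M(\omega)+e^{-(\beta-\tau)\omega}M(\omega)^T\big]d\omega,\qquad M\text{ bounded and Hermitian},$$
are dense in $\mathcal X$. This follows from Hahn–Banach, since a measure on $[0,\beta]$ whose Laplace transform vanishes on $[1,2]$ is zero. A partition of unity therefore gives a continuous map $R$, from the compact set into the convex hull of finitely many such functions, with $\|R(F)-F\|\le1/2$. Define
$$\Psi(K)=k_\delta\Gamma_{\zeta,K}+\big[K_*-\Gamma_*-rR(F_K)\big].$$

For small $r$, the bracket lies in $\mathcal K$ because $K_*-\Gamma_*-\eta B\in\mathcal K$. Given $r$, take $\delta$ so small and $\zeta$ so close to $\zeta_*$ that $\|k_\delta\Gamma_{\zeta,K}-\Gamma_{\zeta_*,K}\|\le r/2$ on $\mathcal K_r$. Then $\Psi$ maps $\mathcal K_r$ continuously into a compact subset of itself. Schauder's theorem gives a fixed point, which is the required $K$. ∎

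Fix these $\delta,\zeta,K$, and the associated $q,D,\Gamma,f$. Realize $\mu_\Gamma$ as the spectral measure of three vectors $v_a'$ in a space $\mathfrak h'$. Likewise realize $\mu_K-\varpi*\mu_\Gamma$ by $v_a''\in\mathfrak h''$. Then $K$ is realized by
$$\mathfrak h=(L^2(\varpi)\otimes\mathfrak h')\oplus\mathfrak h'',\qquad v_a=(1\otimes v_a')\oplus v_a'',$$
where frequencies add on the tensor product.

Let $\mathfrak h_1=1\otimes\mathfrak h'$ and $\mathfrak h_0=\mathfrak h_1^\perp$. On $\mathcal F(\mathfrak h_0)\otimes\mathcal F(\mathfrak h_1)$ we have
$$\Phi(t)=\Phi_0(t)+w(t)\Phi_1(t),\tag{3}$$
and $\Phi_1$ has vacuum covariance $\Gamma(\mathrm i(t-s))$.

By the Riemann–Lebesgue lemma, the projection of $e^{-\mathrm iN\omega}v$ onto $\mathfrak h_1$ tends to zero for every $v\in\mathfrak h$. So for each $h$ there are unit vectors $\chi_{h,N}\in\mathbb C^4\otimes\mathcal F(\mathfrak h_0)$ with
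$$\|e^{-\mathrm iN\hat\omega}\Omega-\chi_{h,N}\otimes\mathrm{vac}\|\to0.\tag{4}$$

### 4.2. A trial state

Choose deterministic $h_j\in\operatorname{supp}\zeta$ whose empirical law tends to $\zeta$. Put $m_j=m_{h_j,K}$ and $q_N=N^{-1}\sum m_jm_j^T$. Give site $j$ its own copy of $\mathbb C^4\otimes\mathcal F(\mathfrak h_0)$, in the state $\chi_{h_j,N}$ at time $-N$. Let $X_j(t)$ be its Heisenberg spin under $-(h_j+\Phi_0(t))\cdot\sigma$, and let $\tilde X_j=X_j-m_j$.

For a polynomial $F(s)$, write $\mathcal T_sF=F(1)-F(0)-F'(0)$. Put $\tilde H(X)=\mathcal T_sH(m+s\tilde X)$. Let $\Gamma_1$ be the part of $\Gamma$ linear in $D$, and define
$$\theta_j(t)=-2w(t)\int_{-N}^tw(s)\operatorname{Im}\Gamma_1(\mathrm i(t-s))\,m_j\,ds,$$
with the imaginary part taken entrywise. Note that $|\theta_j|\le Cw$.

In the interaction picture, evolve from time $-N$ to time $0$ under the Hamiltonian $-G(t)$, where
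$$G(t)=w(t)\tilde H(X(t))+\sum_j\theta_j(t)\cdot X_j(t).$$
Let $\rho$ be the resulting state of the $N$ qubits. For any state, set
$$\Delta(\rho,m)=\binom Np^{-1}\sum_{I,a}\big(\operatorname{Tr}\rho\sigma_I^a-m_I^a\big)^2 .$$

**Proposition 7.** *We have $\mathbb E\Delta(\rho,m)\to0$ and*
$$\lim_N\frac1N\mathbb E\big[\operatorname{Tr}\rho H-H(m)\big]\ge e_\delta:=\int_0^\beta f-\beta e^{\beta\delta/2}f(\beta/2).$$

A related spin–boson description of QAOA circuits for classical spin glasses appears in [Bo].

*Proof.* Take two copies of the system with the same disorder. For each copy, use a time contour running from $-N$ to $0$ and back. Let $\mathcal C$ be the union of the two loops. For operators $Y$ inserted on $\mathcal C$, let $[Y]$ be the initial-state expectation of the contour-ordered product $Y\exp(\mathrm i\int_{\mathcal C}G)$. Unitarity gives the analogue of (1). It also lets us turn the contours back at any time later than all insertions.

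For distinct $u,v\in\mathcal C$, call the entries of
$$\hat D(u,v)=\frac1N\sum_j\tilde X_j(u)\tilde X_j(v)^T,\qquad \hat M(u)=\frac1N\sum_j\tilde X_j(u)m_j^T$$
*symbols*. The *target value* of $\hat M$ is $0$. The target $D(u,v)$ of $\hat D(u,v)$ is $0$ if $u,v$ are on different loops. If $u$ follows $v$ on one loop, at real times $t_u,t_v$, it is $D(\mathrm i(t_u-t_v))$, and $D(v,u)=D(u,v)^T$. Define $\Gamma(u,v)$ and $\Gamma_1(u,v)$ in the same way. Let $\operatorname{ev}$ denote evaluation at the targets. We claim that
$$\mathbb E[P]\to\operatorname{ev}P\quad\text{for every monomial }P\text{ in the symbols.}\tag{5}$$

*Step 1: a cavity identity.* Let $[\cdot]^J$ refer to the system with a set $J$ of sites deleted, where $|J|$ is bounded. Let $S=N^{-1}\sum_jS_j$ be a symbol. In $\mathbb E[S_jP]^J$, discard the terms of $P$ involving site $j$, at cost $O(1/N)$. Expand in the interactions containing $j$, and average their coefficients by Wick's formula. Up to $O(1/N)$ from repeated sites, each contraction is $w(u)w(v)$ times
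$$\Lambda_j(u,v)=\mathcal T_s\mathcal T_r\Big[(m_j+s\tilde X_j(u))\cdot\xi'\big(q_N+s\hat M(u)+r\hat M(v)^T+sr\hat D(u,v)\big)(m_j+r\tilde X_j(v))\Big].$$
The terms with $n$ contractions are bounded by $(C\|w\|_1^2)^n/n!$, uniformly in $N$. Site $j$ is now decoupled, so
$$\mathbb E[SP]^J=\frac1N\sum_{j\notin J}\mathbb E[\mathcal S_jP]^{J\cup\{j\}}+o(1).\tag{6}$$
Here $\mathcal S_j$ is the power series in the symbols obtained by taking the site-$j$ expectation of
$$S_j\exp\Big(\mathrm i\int_{\mathcal C}\theta_j\cdot X_j-\frac12\iint_{\mathcal C^2}w(u)w(v)\Lambda_j(u,v)\Big).$$

*Step 2: the targets solve this identity.* At the target values, up to $o(1)$,
$$\Lambda_j=X_j(u)\cdot\Gamma X_j(v)-X_j(u)\cdot\Gamma_1m_j-m_j\cdot\Gamma_1X_j(v)+m_j\cdot\Gamma_1m_j .$$
For $u$ on either branch of a loop,
$$\int_{\mathcal C}w(v)\Gamma_1(u,v)\,dv=2\mathrm i\int_{-N}^{t_u}w(s)\operatorname{Im}\Gamma_1(\mathrm i(t_u-s))\,ds .$$
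So the last term of $\Lambda_j$ integrates to zero, and the two middle terms cancel $\theta_j$. The first term is exactly the effect of coupling the spin to $w(t)\Phi_1(t)$ in its vacuum. By (3), (4) and Lemma 4,
$$\frac1N\sum_j\operatorname{ev}\mathcal S_j=\operatorname{ev}S+o(1).\tag{7}$$

*Step 3: uniqueness.* Put
$$\epsilon(P)=\sup_k\limsup_N\max_{|J|\le k}\big|\mathbb E[P]^J-\operatorname{ev}P\big|\le2\cdot4^{\deg P}.$$
Suppose $\epsilon(P)=0$ whenever all times in $P$ are at most $t_0$. This holds for $t_0=-\infty$. Take $t_1>t_0$ and turn the contours back at $t_1$.

Call a symbol *new* if it involves a time in $(t_0,t_1]$. Give new symbols a weight $R\ge4$ and the others weight $4$, and extend weights multiplicatively. Let $\Theta\le2$ be the supremum of $\epsilon(P)/\mathrm{weight}(P)$ over monomials with times at most $t_1$.

The polynomial $\Lambda_j(u,v)$ has degree at most $p-1$ in the symbols. It contains new symbols only if $t_u$ or $t_v$ exceeds $t_0$. Hence the coefficients of $\mathcal S_j$ have a majorant, independent of $N$ and $j$, of total weighted mass at most
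$$4\exp\Big(C+CR^{p-1}\int_{t_0}^{t_1}w\Big),$$
where $C$ does not depend on $R,t_0,t_1$. Choose $R=8e^{C+1}$ and require $CR^{p-1}\int_{t_0}^{t_1}w\le1$. The mass is then at most $R/2$.

Apply (6) and (7) to a new symbol $S$. The reverse Fatou lemma gives $\epsilon(SP)\le\frac12\Theta\,\mathrm{weight}(SP)$. Monomials with no new symbol have $\epsilon=0$. Thus $\Theta\le\Theta/2$, so $\Theta=0$. Since $w\in L^1$, finitely many steps reach time $0$. This proves (5).

*Step 4: the energy.* Let $u_1,u_2$ be the points at time $0$ on the two loops. Up to $O(1/N)$, $\Delta(\rho,m)$ is the bracket of a polynomial in $\hat D(u_1,u_2),\hat M(u_1),\hat M(u_2)$ with no constant term. So $\mathbb E\Delta(\rho,m)\to0$.

Likewise $\mathbb E\sum_j|\operatorname{Tr}\rho\sigma_j-m_j|^2=o(N)$. Since $\mathbb E|\nabla H(m)|^2=O(N)$, the term of $H$ linear in $\sigma-m$ contributes $o(N)$. What remains is $\mathbb E[\tilde H(X(u_1))]$. By Gaussian integration by parts and (5),
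$$\frac1N\mathbb E[\tilde H(X(u_1))]\to\mathrm i\int_{\mathcal C}w(v)\,\mathcal T_s\mathcal T_r\,\xi\big(q+srD(u_1,v)\big)dv=-2\int_0^\infty w(t)\operatorname{Im}f(\mathrm it)\,dt .$$
This equals $2\int_{\omega>0}(1-e^{-\beta\omega})S(\omega)\,\mu_f(d\omega)$, where
$$S(\omega)=\int_0^\infty w(t)\sin(\omega t)\,dt=\mathrm{p.v.}\!\int\frac{\varpi(x)}{\omega-x}\,dx.$$
Since $\varpi$ is symmetric and unimodal, $S(\omega)\ge0$ for $\omega>0$. By Jensen's inequality, $S(\omega)\ge1/\omega$ for $\omega>\delta$. The limit is therefore at least
$$\int_0^\beta\int_{|\omega|>\delta}e^{-\tau\omega}\mu_f(d\omega)\,d\tau .$$
This is at least $e_\delta$, because $e^{-\tau\omega}\le e^{\beta\delta/2}e^{-\beta\omega/2}$ for $|\omega|\le\delta$. ∎

### 4.3. Optimizing the Bloch vectors

So far $m$ is independent of the disorder. We remove this restriction by uniform concentration, following an idea of Subag [Su].

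Choose $\epsilon_N\to0$ with $\mathbb P(\Delta(\rho,m)>\epsilon_N)\to0$. For a rearrangement $m'$ of $m$, let
$$U(m')=\max\{\operatorname{Tr}\rho'H-H(m'):\ \rho'\text{ a state},\ \Delta(\rho',m')\le\epsilon_N\}\ge0.$$
By exchangeability, all these variables have the same mean. By Proposition 7 and Lemma 2, this mean is at least $N(e_\delta-o(1))$.

Each $U(m')$ is $C\sqrt{\epsilon_NN}$-Lipschitz in the Gaussians, and there are at most $|\operatorname{supp}\zeta|^N$ rearrangements. Hence $\mathbb E\max_{m'}|U(m')-\mathbb EU(m')|=o(N)$. Since $\lambda_{\max}(H)\ge H(m')+U(m')$ for every $m'$, Proposition 3 gives
$$\liminf_N\mathbb E\lambda_{\max}(H)/N\ge\mathcal G(\nu_{\zeta,K})+e_\delta .$$
Let $(\delta,\zeta,K)\to(0,\zeta_*,K_*)$ and take the supremum over admissible triples. This proves $\liminf_N\mathbb E\lambda_{\max}(H)/N\ge E^*$.

## 5. The upper bound

We extract an admissible triple from a perturbed Gibbs state. Fix $\beta\ge1$, and set $\kappa=\beta^{-1/7}$ and $\eta=\beta^{-2}$. Constants $C$ may depend on $\beta$, while constants $C_0$ do not.

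### 5.1. The perturbation

Let $\lambda=1/\log N$ and $\lambda'=N^{-1/20}$. Form $\mathbf H=H+V$ by adding four kinds of terms at each site $j$.

* **Field.** Add $\kappa z_j\cdot\sigma_j$, with independent standard Gaussian $z_j\in\mathbb R^3$.
* **Bath.** Add qubits indexed by $a\le3$ and $l\le N$, each with the term $-(1+l/N)|1\rangle\langle1|$. Add the coupling $\sigma_j\cdot\psi_j$, where $\psi_j^a$ is $\sqrt{\eta/N}$ times the sum over $l$ of their $\sigma^1$ matrices.
* **Probes.** For $a,b\le3$ and integers $0\le k,l\le\log\log N$, add a three-level system with the terms
$$k|1\rangle\langle1|+l|2\rangle\langle2|+\lambda\big(\sigma_j^b\otimes|0\rangle\langle1|+\sigma_j^a\otimes|0\rangle\langle2|+\text{h.c.}\big).$$
* **Signs.** Let $\mathcal A$ consist of the three Pauli matrices and the Hermitian real and imaginary parts of each probe's $|1\rangle\langle2|$. For $A\in\mathcal A$, add a classical spin $y_{j,A}=\pm1$ with the term $\lambda'y_{j,A}A_j$.

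The probe and sign couplings at one site have total norm $o(1)$. In the decoupled bath, the $n$th time-ordered moments of $\psi_j$ are bounded by $\eta^{n/2}(n-1)!!$, since each bath qubit must occur an even number of times. They converge to the Wick moments of $\eta B$.

Let $\Pi(A)=\beta^{-1}\log\operatorname{Tr}e^{\beta A}$, and let $\Pi_0$ be its value for the decoupled auxiliary systems alone. A trial state gives
$$\Pi(H+V)\ge\lambda_{\max}(H)+\Pi_0-\kappa\textstyle\sum|z_j|.$$
The moment bound gives
$$\Pi(V)\le\Pi_0+\kappa\textstyle\sum|z_j|+N\big(\beta^{-1}\log2+\tfrac92\beta\eta+o(1)\big).$$
By convexity, the Gibbs expectation of $H$ is at least $\Pi(H+V)-\Pi(V)$.

Now choose $s$ uniformly in $\{0,\dots,\lfloor\sqrt N\rfloor\}$. Sample the signs at sites $1,\dots,s$ from their Gibbs law and freeze them. Let $\langle\cdot\rangle$ be the resulting Gibbs state. From now on, $\mathbb P$ and $\mathbb E$ include this sampling. The preceding bounds give
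$$\mathbb E\lambda_{\max}(H)/N\le\mathbb E\langle H\rangle/N+C_0\kappa+o(1).\tag{8}$$

Put $m_j=\langle\sigma_j\rangle$ and
$$q_N=\frac1N\sum_jm_jm_j^T,\qquad Q_N(\tau)=\frac1N\sum_j\langle\sigma_j(\tau)\sigma_j(0)^T\rangle,\qquad D_N=Q_N-q_N\in\mathcal K.$$
Define $\Gamma_N,f_N$ from $q_N,D_N$ by (2).

### 5.2. Factorization

Take independent replicas of $\langle\cdot\rangle$, indexed by $\alpha$. An *edge* is an insertion
$$\frac1N\sum_j\sigma_j^{a,\alpha}(\tau)\,\sigma_j^{b,\alpha'}(\tau'),\qquad(\alpha,\tau)\ne(\alpha',\tau').$$
Its expectation is $Q_N(\tau-\tau')_{ab}$ if $\alpha=\alpha'$, and $(q_N)_{ab}$ otherwise.

**Lemma 8.** *For any fixed finite family of edges, the expectation of their product minus the product of their expectations tends to zero in probability.*

The proof combines the pinning argument of [Mo] with probes that record two-time functions. Auxiliary fermions serve a similar purpose in [He].

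*Proof. Step 1: one-site observables.* Let $y_j$ be the vector of signs at site $j$. Given the disorder, the chain rule for mutual information gives
$$\sum_sI(y_{s+1};y_N\mid y_1,\dots,y_s)\le|\mathcal A|\log2 .$$
By exchangeability and Pinsker's inequality, $|\operatorname{Cov}(y_{i,A},y_{j,A})|$ has mean $O(N^{-1/5})$, on average over distinct unfrozen $i,j$.

Write $(A;A')=\beta^{-1}\int_0^\beta\langle A(\tau)A'(0)\rangle d\tau-\langle A\rangle\langle A'\rangle$. Taylor expansion in the two sign couplings, with remainders bounded by (1), gives
$$\operatorname{Cov}(y_{i,A},y_{j,A})=\beta^2\lambda'^2\big((A_i;A_j)+O(\lambda')\big).$$
Hence $N^{-2}\sum_{i,j}\mathbb E|(A_i;A_j)|=O(N^{-1/20})$.

Let $\bar A=N^{-1}\sum_ju_j(A_j-\langle A_j\rangle)$ with $u\in[-1,1]^N$. The spectral theorem and $x\coth x\le1+x^2/3$ give
$$\langle\bar A^2\rangle\le(\bar A;\bar A)+\tfrac\beta{12}\|[\bar A,[\bar A,\mathbf H]]\|.$$
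The one-site terms contribute $O(N^{-1/2})$ in mean to the double commutator, uniformly in $u$. The function $t\mapsto e^{\mathrm itN\bar A}He^{-\mathrm itN\bar A}$ has frequencies in $[-2p,2p]$. So by Bernstein's inequality, $H$ contributes at most $4p^2\|H\|/N^2$. Thus $\mathbb E\sup_u\langle\bar A^2\rangle=O(N^{-1/20})$.

Let $Y$ range over products of a bounded number of operators $\sigma_j^a$, inserted at a fixed finite set of times. At cost $O(1/N)$, we may commute $\bar A(\tau)$ past factors at the same time. It is then adjacent to $\varrho^\epsilon$, where $\varrho$ is the Gibbs density matrix and $\epsilon\in(0,1/2]$ depends only on the times. The three-lines theorem bounds the Schatten norm:
$$\|\bar A\varrho^\epsilon\|_{1/\epsilon}\le\langle\bar A^2\rangle^\epsilon\|\bar A\|^{1-2\epsilon}.$$
Hölder's inequality now gives, for some $c>0$,
$$\mathbb E\sup_{u,Y}|\langle\bar A(\tau)Y\rangle|=O(N^{-c}).\tag{9}$$
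The same then holds for bounded complex $u$.

*Step 2: edges between replicas.* Apply (9) with $u_j=\langle\sigma_j^b(\tau')Y'\rangle$, and then with $u_j=m_j^a$. Uniformly in $Y,Y'$, in probability,
$$\frac1N\sum_j\langle\sigma_j^a(\tau)Y\rangle\langle\sigma_j^b(\tau')Y'\rangle=(q_N)_{ab}\langle Y\rangle\langle Y'\rangle+o(1).$$

*Step 3: edges within a replica.* For $\tau>\tau'$, put
$$F_Y(\tau,\tau')=\frac1N\sum_j\langle\sigma_j^a(\tau)\sigma_j^b(\tau')Y\rangle-Q_N(\tau-\tau')_{ab}\langle Y\rangle .$$
Fix a probe $(a,b,k,l)$ and let $O=|1\rangle\langle2|$. Two hops are needed to pass from level $1$ to level $2$. So Duhamel's expansion in this probe's couplings gives
$$\langle O_j(0)Y\rangle=\frac{\lambda^2}{1+e^{\beta k}+e^{\beta l}}\iint_{\tau>\tau'}e^{k\tau'+l(\beta-\tau)}\langle\sigma_j^a(\tau)\sigma_j^b(\tau')Y\rangle+O(\lambda^3).$$
We have restored the couplings in the bracket on the right, which changes it by $O(\lambda)$. Combining this with (9), for all $k,l$,
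$$\sup_Y\Big|\iint_{\tau>\tau'}e^{k\tau'-l\tau}F_Y\Big|\to0\quad\text{in probability.}\tag{10}$$

It remains to prove equicontinuity. The function $F_Y$ jumps by $O(1/N)$ when $\tau$ or $\tau'$ crosses a time of $Y$. Elsewhere, differentiating in $\tau$ replaces $\sigma_j^a$ by $[\sigma_j^a,\mathbf H]$, and similarly for $\tau'$.

For the part $R_j=[\sigma_j^a,H]$, use
$$\Big\|\sum_jR_jM\sigma_j^b\Big\|_r\le\sqrt N\,\Big\|\sum_jR_j^*R_j\Big\|^{1/2}\|M\|_r .$$
Since $R_j^*=-R_j$, this holds for $r=1,\infty$ by Cauchy–Schwarz, and for all $r$ by interpolation. By Hölder's inequality, this part of the derivative is at most $C\sqrt{L_N}$.

The bath part inserts one factor $\psi_j$. It is $O(1)$: expand in $\sigma_j\cdot\psi_j$, use the moment bound, and note that the denominator is at least $1$. The remaining terms contribute at most $C(1+N^{-1}\sum|z_j|)$.

So, up to $O(1/N)$, the $F_Y$ have a common Lipschitz constant that is bounded in probability. The exponentials in (10) span a dense set of continuous functions. By Arzelà–Ascoli, $\sup_Y\|F_Y\|_\infty\to0$ in probability.

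Steps 2 and 3 let us remove the edges one at a time. ∎

### 5.3. Self-consistency

Put $K_N=\Gamma_N+\eta B$.

**Lemma 9.** *There are random laws $\zeta_N$ on $\mathbb R^3$, with $\mathbb E\int|h|\,d\zeta_N\le C$, such that in probability*
$$W_2(\nu_m,\nu_{\zeta_N,K_N})+\|D_N-D_{\zeta_N,K_N}\|\to0.$$

*Proof.* Use primes for the system with site $N$ deleted. Lemma 8 holds for it, with the same proof. Under the law $\mathbb P'$, sample the frozen signs from that system, so that $z_N$ and the couplings involving site $N$ are independent of $\langle\cdot\rangle'$. Include the decoupled bath of site $N$ in $\langle\cdot\rangle'$. Set
$$h_N=\kappa z_N+\langle\varphi_N\rangle',\qquad\Psi=\varphi_N-\langle\varphi_N\rangle'+\psi_N .$$

Drop the probe and sign couplings of site $N$, at cost $o(1)$. Let $Y_1$ be an insertion on qubit $N$ and $Y_2$ an insertion on the others. Then $\langle Y_1Y_2\rangle=W[Y_1Y_2]/W[1]$, where $W[1]\ge1$ and
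$$W[Y_1Y_2]=\sum_n\frac1{n!}\sum_{a_1,\dots,a_n}\int_{[0,\beta]^n}\Big\langle Y_1\prod_k\sigma^{a_k}(\tau_k)\Big\rangle_{h_N}\Big\langle Y_2\prod_k\Psi^{a_k}(\tau_k)\Big\rangle'd\tau .$$
The first bracket is bounded by (1). The second has $L^2(\mathbb P')$ norm $O(C^n\sqrt{n!})$ by Wick's formula. We may therefore take limits termwise.

Compute the first two moments of the second bracket over the couplings involving site $N$. Use a fresh replica for each factor $\langle\varphi_N\rangle'$, and note that complex conjugation reflects the times. Each Wick contraction is then a polynomial in edges, up to $O(1/N)$. By Lemma 8, the contraction of two centered fields may be replaced by $\Gamma_N'(\tau-\tau')$ within a replica, and by $0$ between replicas.

Hence, for $Y_2=1$, the bracket differs by $o(1)$ in $L^2$ from the Wick moment of $K_N'=\Gamma_N'+\eta B$. It follows that, in $\mathbb P'$-probability and uniformly in $\tau$,
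$$m_N-m_{h_N,K_N'}\to0,\qquad\langle\sigma_N(\tau)\sigma_N(0)^T\rangle-m_Nm_N^T-D_{h_N,K_N'}(\tau)\to0.\tag{11}$$

If $Y_2$ is a centered edge, the same computation gives a second moment tending to zero. So $Q_N(\tau)-Q_N'(\tau)\to0$. If $Y_2=\sigma_j^a-\langle\sigma_j^a\rangle'$, the second moment averaged over $j$ tends to zero. So $N^{-1}\sum_{j<N}|m_j-m_j'|^2\to0$. Thus $K_N-K_N'\to0$ in $L^1[0,\beta]$, and by Lemma 5 we may replace $K_N'$ by $K_N$ in (11).

Next we pass from $\mathbb P'$ to $\mathbb P$. Given the frozen signs $y$, let $r_y$ be the ratio of the partition functions with and without the field and all couplings of site $N$. Peierls–Bogoliubov gives $r_y\ge1$, and the Wick bound gives $\mathbb E'r_y^2\le C$. The density $d\mathbb P/d\mathbb P'$ is $r_y$ divided by its average over $y$, so it is at most $r_y$. Therefore (11) holds in $\mathbb P$-probability, and $\mathbb E|h_N|\le C$.

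Define $h_j$ in the same way at each unfrozen site, and set $h_j=0$ at the others. By exchangeability, their empirical law $\zeta_N$ has the required properties. ∎

By Lemmas 5 and 9, the sequence $(\zeta_N,K_N)$ is tight. Every subsequential limit in law satisfies $K=\Gamma_{\zeta,K}+\eta B$ almost surely, so it is admissible. By continuity and boundedness,
$$\limsup_N\mathbb E\Big[\mathcal G(\nu_m)+\int_0^\beta f_N-\beta f_N(\beta/2)\Big]\le E^*.\tag{12}$$

### 5.4. The energy

Put $e_N=\int_0^\beta f_N$ and $d_N=\operatorname{tr}D_N(\beta/2)\in[0,3]$.

**Lemma 10.** *For $F=1$ and for $F=d_N$,*
$$N^{-1}\mathbb E\big[F\,(\langle H\rangle-H(m))\big]=\mathbb E[Fe_N]+o(1).$$

*Proof.* Integrate by parts in $c_N\sum g_{I,a}(\langle\sigma_I^a\rangle-m_I^a)$. The derivatives of $F$, and of the log-probability of the frozen signs, are $O(c_N)$. They contribute at most $C\,\mathbb E\Delta(\langle\cdot\rangle,m)^{1/2}$, which tends to zero by Lemma 8.

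For the other terms, use
$$\frac{\partial\langle Y\rangle}{\partial g_{I,b}}=c_N\int_0^\beta\big(\langle\sigma_I^b(\tau)Y(0)\rangle-\langle\sigma_I^b\rangle\langle Y\rangle\big)d\tau .$$
The sums over $I$ are again polynomials in edges, up to $O(1/N)$. By Lemma 8, differentiating $\langle\sigma_I^a\rangle$ contributes $\int_0^\beta[\xi(Q_N)-\xi(q_N)]$. Differentiating $m_I^a$ contributes $\int_0^\beta\xi'(q_N):D_N$. The difference is $e_N$. ∎

It remains to bound $\beta f_N(\beta/2)$. Integrate by parts in $z_j$ in the unfrozen Gibbs state, and apply Jensen's inequality to the frozen signs. This gives
$$2\ge\frac1N\sum_j\mathbb E\,z_j\cdot m_j\ge\kappa\,\mathbb E\int_0^\beta\operatorname{tr}D_N\ge\kappa\beta\,\mathbb Ed_N .$$
So $\mathbb Ed_N\le2\kappa^6$. By Lemma 10, Lemma 2 and Cauchy–Schwarz, $\mathbb E[d_Ne_N]\le C_0\kappa^3+o(1)$.

We have $f_N(\beta/2)\le C_0d_N^2$ by (2), and also $\beta f_N(\beta/2)\le e_N$. Use the first bound when $d_N\le\kappa^2$, and the second otherwise:
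$$\mathbb E\,\beta f_N(\beta/2)\le C_0\kappa^2\beta\,\mathbb Ed_N+\kappa^{-2}\,\mathbb E[d_Ne_N]\le C_0\kappa+o(1).\tag{13}$$

By Lemma 10 and Proposition 3,
$$\mathbb E\langle H\rangle/N\le\mathbb E[\mathcal G(\nu_m)+e_N]+o(1).$$
Combining this with (8), (12) and (13) gives
$$\limsup_N\mathbb E\lambda_{\max}(H)/N\le E^*+C_0\beta^{-1/7}.$$
Letting $\beta\to\infty$ completes the proof of Theorem 1. ∎
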